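\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\bC{\mathbb{C}}
\def\bF{\mathbb{F}}
\def\bK{\mathbb{K}}
\def\bT{\mathbb{T}}
\def\bZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\eps{\varepsilon}
\def\ffi{\varphi}
\def\Tr{\operatorname{Tr}}
\def\Ad{\operatorname{Ad}}
\def\ent{\operatorname{ent}}
\def\vol{\operatorname{vol}}
\def\proj{\mathrm{proj}}
\def\op{\mathrm{op}}
\def\vt{\mathbin{\bar\otimes}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Microstate entropy of automorphisms]
{Microstate entropy of automorphisms and hyperbolic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

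\begin{abstract}
We use matricial microstates to define an entropy for automorphisms of tracial von
Neumann algebras, invariant under outer conjugacy. Our main result is a formula of
Pesin type (Theorem \ref{T-3.1}), which computes this entropy as a Fuglede--Kadison
determinant. For an automorphism of a free group or a surface group the value is minus
the $L^2$-torsion of the mapping torus. A pseudo-Anosov map therefore has entropy
exactly $\vol/6\pi$. We deduce that the volume of a fibered hyperbolic $3$-manifold with
fundamental group $\Gamma$ is an isomorphism invariant of the II$_1$ factor of the fiber
product $\Gamma\times_{\bZ}\Gamma$.
\end{abstract}

\maketitle

\section*{Introduction}

A principal aim of Voiculescu's microstate theory \cite{V2,V3} is to obtain numerical
invariants of von Neumann algebras by measuring sets of matricial approximants. The free
entropy $\chi$ measures these sets by Euclidean volume. Its version $\chi_\proj$ for
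projections, developed by Hiai and Ueda \cite{HU}, uses the invariant measures on
Grassmannians. Both depend on the generators. The free entropy dimension $\delta_0$
depends only on the $*$-algebra generated \cite{V4}, but the isomorphism
$L(\bF_2)\cong L(\bF_3)$ announced in \cite{OA} prevents it from being an invariant of
the von Neumann algebra. The $1$-bounded entropy of Jung \cite{J2} and Hayes \cite{Ha} is
such an invariant, but it is infinite for free group factors.

Ergodic theory suggests another question. The amount of information in a non-atomic
probability space is infinite, while the rate at which a transformation produces
information is often finite and computable. We therefore fix an automorphism $\theta$,
cover the microstates of $(x,\theta(x),\dots,\theta^k(x))$ at a fixed small scale, and
take the growth rate in $k$. The resulting number $\ent(\theta)$ depends neither on the
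generators $x$ nor on inner perturbations of $\theta$. Our main theorem evaluates it when
$\theta$ is given by polynomials and the generators are regular in a suitable sense.
Finiteness of $\chi$ or of $\chi_\proj$ is enough. In particular, if $f$ is an
orientation-preserving homeomorphism of a compact orientable surface $\Sigma$ of negative
Euler characteristic, then the induced automorphism $\theta_f$ of $L(\pi_1\Sigma)$
satisfies
$$
\ent(\theta_f)=\frac{\vol(T_f)}{6\pi},
$$
where $\vol(T_f)$ is the total volume of the hyperbolic pieces of the mapping torus. When
$\Sigma$ has boundary, $L(\pi_1\Sigma)$ is a free group factor. Thus hyperbolic volume
can be read off from a conjugacy class in its outer automorphism group. Combining the
formula with prime factorization, we also show that for pseudo-Anosov $f$ the II$_1$
factor of the finitely presented group
$(\pi_1\Sigma\times\pi_1\Sigma)\rtimes_{f\times f}\bZ$ determines $\vol(T_f)$ exactly. We
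do not decide whether the factor $L(\pi_1T_f)$ alone does so.

Here is the closest earlier work known to us. The Connes--St{\o}rmer entropy \cite{CSt}
is based on finite-dimensional subalgebras, and vanishes even for the free shift
\cite{St}. Voiculescu \cite{V3} considered free entropy dimension along orbits of a
group action. That quantity records the coefficient of $\log(1/\eps)$ in covering
estimates, whereas ours records a term which stays bounded as $\eps\searrow0$. The two
halves of our formula are modeled on the theorems of Ruelle \cite{Ru} and Pesin
\cite{Pe}, and the use of full dimension to force equality comes from Ledrappier and
Young \cite{LY}. Li and Thom \cite{LT} identified the classical entropy of algebraic
actions with $L^2$-torsion. Lyapunov exponents for von Neumann algebra valued cocycles
were studied in \cite{BHL}, and the torsion of free-by-cyclic groups in \cite{Cl}. The
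relation between torsion and volume is due to L\"uck and Schick \cite{LS}. Our covering
estimates use the iteration over scales of Jung \cite{J3}, as simplified by Hayes, Jekel
and Kunnawalkam Elayavalli \cite{HJK2}. There it proves finiteness of an entropy. Here we
make it uniform along an orbit, and this yields an exact value.

The definition and its invariance properties occupy \S1. In \S2 we introduce the
determinant that plays the role of the sum of positive Lyapunov exponents, and in \S3 we
prove the entropy formula. It is applied to groups in \S4 and to projections in \S5. The
application to II$_1$ factors is in \S6.

\section{Definition}

Throughout, $(\cM,\tau)$ is a finitely generated tracial $W^*$-probability space that
embeds in $\mathcal R^\omega$, and $\theta$ is a $\tau$-preserving automorphism. Let
$x=(x_1,\dots,x_d)$ be self-adjoint generators, let $R>\max_i\|x_i\|$, and put
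$$
x^{[k]}:=(x,\theta(x),\dots,\theta^k(x)).
$$
The microstate space $\Gamma_R(x^{[k]};N,m,\gamma)$ consists of all $X=(X_0,\dots,X_k)$,
each $X_j$ being a $d$-tuple of self-adjoint $N\times N$ matrices of norm at most $R$,
whose normalized moments of degree at most $m$ are within $\gamma$ of those of $x^{[k]}$.
The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to normalized traces. For a tuple,
$\|\cdot\|_2^2$ is summed over the entries.

Let $K_\eps(\Omega)$ be the least number of sets needed to cover $\Omega$, each of
diameter at most $\eps$ in the metric $\max_j\|X_j-X_j'\|_2$. Set
$$
\bK_\eps(x,\theta;k):=\inf_{m,\gamma}\,\limsup_{N\to\infty}\frac1{N^2}
\log K_\eps\bigl(\Gamma_R(x^{[k]};N,m,\gamma)\bigr).
$$
This is finite and non-negative. It is subadditive in $k$, because every block of
consecutive terms of the orbit has the same distribution as an initial block. We define
the {\it microstate entropy} of $\theta$ by
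\begin{equation}\label{F-1.1}
\ent(\theta):=\sup_{\eps>0}\,\lim_{k\to\infty}\frac1k\,\bK_\eps(x,\theta;k)\in[0,\infty].
\end{equation}
For $k=0$ we write $\bK_\eps(x)$. Jung's formula \cite{J1} reads
\begin{equation}\label{F-1.2}
\delta_0(x)=\limsup_{\eps\searrow0}\frac{\bK_\eps(x)}{\log(1/\eps)}.
\end{equation}

A statement about {\it good} microstates means one that holds when $m,N$ are large and
$\gamma$ is small, depending on the parameters fixed beforehand. If $z$ is a finite
self-adjoint tuple in $W^*(y)$, then every good microstate of $y$ extends to a microstate
of $(y,z)$ of any prescribed accuracy, with any cutoff larger than $\max_i\|z_i\|$ on the
new entries. To see this, approximate $z$ in $\|\cdot\|_2$ by polynomials in $y$ and
truncate by functional calculus.

\begin{prop}\label{P-1.1}
The number $\ent(\theta)$ does not depend on $x$ or $R$.
\end{prop}

\begin{proof}
Let $y$ be another generating tuple, with its own cutoff. Choose self-adjoint polynomials
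$F$ with $\|y-F(x)\|_2<\eps/3$, and let $L>0$ be a $\|\cdot\|_2$-Lipschitz constant for
$F$ on tuples of norm at most $R$. A good microstate $Y$ of $y^{[k]}$ extends to a
microstate $(Y,X)$ of $(y^{[k]},x^{[k]})$ with $\|Y_j-F(X_j)\|_2\le\eps/3$ for all $j$.
Hence $\bK_\eps(y,\theta;k)\le\bK_{\eps/3L}(x,\theta;k)$. Since $L$ is independent of
$k$, the assertion follows by symmetry.
\end{proof}

If $\cM$ is a II$_1$ factor and $t>0$, we write $\theta_t$ for any automorphism of the
amplification $\cM^t$ that corresponds to $\theta$ under the canonical identification
$\mathrm{Out}(\cM^t)=\mathrm{Out}(\cM)$. Part (iii) below is the dynamical counterpart of
the amplification formula in \cite{HJK1}.

\begin{prop}\label{P-1.2} \
\begin{itemize}
\item[(i)] $\ent(\Ad u\circ\theta)=\ent(\theta)$ for every unitary $u\in\cM$. Thus $\ent$
is an invariant of outer conjugacy.
\item[(ii)] $\ent(\mathrm{id})=0$, and $\ent(\theta^n)=|n|\ent(\theta)$ for $n\ne0$.
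\item[(iii)] If $\cM$ is a II$_1$ factor, then $\ent(\theta_t)=t^{-2}\ent(\theta)$.
\end{itemize}
\end{prop}

\begin{proof}
(i)\enspace Write $u=e^{ia}$ with $a$ self-adjoint, and include $a$ among the generators.
For $\theta'=\Ad u\circ\theta$ we have $\theta'^j=\Ad u_j\circ\theta^j$ with
$u_j=u\theta(u)\cdots\theta^{j-1}(u)$. A good microstate $X'$ of the $\theta'$-orbit
therefore comes with a microstate $X$ of the $\theta$-orbit such that
$$
\|X_j'-U_jX_jU_j^*\|_2\le\eps,\qquad U_j:=e^{iA_0}\cdots e^{iA_{j-1}},
$$
where $A_j$ is the entry of $X_j$ corresponding to $a$. Fix $l\ge1$. Specify $X$ up to
diameter $\eps/l$, and each of $U_0,U_l,U_{2l},\dots$ up to diameter $\eps$. Since
$A\mapsto e^{iA}$ is a $\|\cdot\|_2$-contraction, this specifies every $U_j$ up to
diameter $2\eps$. So, with $C$ depending only on $d$ and $R$,
$$
\bK_{C\eps}(x,\theta';k)\le\bK_{\eps/l}(x,\theta;k)+(k/l+1)\log(C/\eps).
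$$
Divide by $k$ and let $k\to\infty$, $l\to\infty$, $\eps\searrow0$ in this order. This
gives $\ent(\theta')\le\ent(\theta)$, and the converse follows by symmetry.

(ii)\enspace For the identity all $X_j$ are arbitrarily close to $X_0$. The case $n=-1$
follows by reversing the orbit. For $n\ge1$, compute $\ent(\theta^n)$ with the generators
$x^{[n-1]}$.

(iii)\enspace We may assume $t<1$. Choose a projection $e$ of trace $t$ and partial
isometries $v_1=e,v_2,\dots,v_n$ with $\sum_iv_iv_i^*=1$, $v_i^*v_i=e$ for $i<n$, and
$e':=v_n^*v_n\le e$. They generate a finite-dimensional algebra $\mathcal F$. By (i) we
may assume that $\theta$ fixes $\mathcal F$ pointwise, and take
$\theta_t=\theta|_{e\cM e}$. The corner $e\cM e$ is generated by $e'$ and the elements
$v_i^*x_av_j$. Let $y$ be a finite self-adjoint generating tuple for it containing $e'$,
and let $z$ be one for $\mathcal F$. Then $(y,z)$ generates $\cM$.

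A good microstate of $z$ is close to a unitary conjugate of a fixed representation of
$\mathcal F$ in which $e$ has rank $(t+o(1))N$. Specifying the conjugating unitary up to
$\eps$ costs $(C/\eps)^{N^2}$, independently of $k$. After conjugation, the entries
corresponding to $y^{[k]}$ are close to microstates of $e\cM e$ in that corner. This
gives $\ent(\theta)\le t^2\ent(\theta_t)$. Conversely, in a good microstate of $y^{[k]}$
of size $N'$, round the entry $e'$ to a projection of rank $r=\lfloor\tau(e')N'/t\rfloor$.
It then extends to a microstate of $(y,z)^{[k]}$ of size $(n-1)N'+r=(t^{-1}+o(1))N'$.
Distances between the $y$-entries change by a fixed factor, which gives the reverse
inequality.
\end{proof}

\section{Lyapunov sum}

Let $\cA$ be the $*$-algebra generated by $x$, and assume from now on that
$\theta(\cA)\subset\cA$. Fix self-adjoint polynomials $P=(P_1,\dots,P_d)$ with
$\theta(x)=P(x)$. Put
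$$
\cE:=\cM\vt\cM^\op,\qquad\alpha:=\theta\otimes\theta^\op,
$$
and let $u\in\cE\rtimes_\alpha\bZ$ be the canonical unitary, so that $uau^*=\alpha(a)$.
We write $\Tr$ for the non-normalized trace on matrices over a tracial algebra. For $a$ in
a corner of such a matrix algebra, $\det a:=\exp\Tr(\log|a|)$ is the Fuglede--Kadison
determinant, computed in that corner. It is multiplicative and invariant under
similarity. On a block triangular operator it is the product of the determinants of the
diagonal blocks.

For a tuple $F$ of polynomials let $\partial F(x)$ be its Jacobian, that is, the matrix
over $\cE$ of its free difference quotients. Let $p\in M_d(\cE)$ be the projection onto
$$
Z:=\bigcap\{\ker\partial F(x):F(x)=0\}\subset L^2(\cE)^d,\qquad D:=\Tr p.
$$
Thus $Z$ is the space of derivations $\cA\to L^2(\cE)$, recorded by their values on $x$.
If $F(x)=0$, then $(F\circ P)(x)=0$, and the chain rule gives
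$\alpha(\partial F(x))\,\partial P(x)\,p=0$. Hence $A:=\partial P(x)\,p$ satisfies
$A=\alpha(p)A$, and $u^*A$ belongs to the corner $pM_d(\cE\rtimes_\alpha\bZ)p$. We define
the {\it Lyapunov sum}
\begin{equation}\label{F-2.1}
\lambda(\theta):=\log\det(p-u^*A).
\end{equation}
For comparison, a scalar matrix $A$ with eigenvalues $\mu_i$ has
$\log\det(1-u^*A)=\sum_i\log^+|\mu_i|$, by Jensen's formula.

Put $p_j:=\alpha^j(p)$ and $A_j:=\alpha^j(A)$, and consider
$$
J_k:\bigoplus_{j=0}^kp_jL^2(\cE)^d\to\bigoplus_{j=1}^kp_jL^2(\cE)^d,\qquad
(J_k\xi)_j:=\xi_j-A_{j-1}\xi_{j-1}.
$$
This operator is onto, and its kernel has dimension $D$. Set $G_k:=J_kJ_k^*$ and
$G:=(p-u^*A)(p-u^*A)^*$. The derivatives of the iterates are
$$
B_0:=1,\qquad B_j:=\partial P(\theta^{j-1}(x))\cdots\partial P(x),
$$
and we put $S_k:=\sum_{j=0}^kB_j^*B_j\ge1$.

\begin{lemma}\label{L-2.1} \
\begin{itemize}
\item[(1)] $\det(pS_kp)=\det G_k$, and $\det(qS_kq)\ge\det(pS_kp)$ for every projection
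$q\ge p$.
\item[(2)] $0\le\lambda(\theta)<\infty$, and
$$
\lambda(\theta)=\lim_{k\to\infty}\frac1{2k}\log\det(pS_kp)
=\inf_{k\ge1}\frac1{2k}\log\det(pS_kp).
$$
\item[(3)] $\sup_{k\ge1}k^{-1}\Tr\log^+(\sigma/G_k)\to0$ as $\sigma\searrow0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B$ be the column $(B_1,\dots,B_k)^t$, and let $L$ be the restriction of $J_k$ to the
coordinates $1,\dots,k$. Then $L$ is triangular with identity diagonal, and
$J_k=L\,[-Bp,\ 1]$. Hence $\det G_k=\det(1+BpB^*)$. For any projection $q$ we have
$\det(qS_kq)=\det(1+BqB^*)$, which increases with $q$. This proves (1), and shows that
$\det G_k\ge1$.

Represent the crossed product in $\cE\vt B(\ell^2\bZ)$, with $a\in\cE$ acting as
$\mathrm{diag}(\alpha^j(a))$ and $(u^*\xi)_j=\xi_{j-1}$. Then $G$ is tridiagonal and
$G_k$ is its compression to the coordinates $1,\dots,k$. This has two consequences for
continuous functions $g$ on $[0,\|G\|]$. First, $k^{-1}\Tr g(G_k)\to\Tr g(G)$, as one
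checks for polynomials. Second, Jensen's trace inequality \cite{BK} gives
\begin{equation}\label{F-2.2}
\Tr g(G_k)\le k\Tr g(G)\qquad\text{if $g$ is convex}.
\end{equation}
Here $\Tr g(G)$ is taken in $pM_d(\cE\rtimes_\alpha\bZ)p$. Apply both statements to
$g(s)=-\log(s+\eta)$ and let $\eta\searrow0$. We obtain
$$
\limsup_{k\to\infty}\frac1k\log\det G_k\le2\lambda(\theta)\le\inf_k\frac1k\log\det G_k,
$$
which proves (2). In particular $\log G$ is integrable, so $\Tr\log^+(\sigma/G)\to0$.
Now (3) follows from \eqref{F-2.2} with $g(s)=\log^+(\sigma/(s+\eta))$.
\end{proof}

Let $Q$ be a finite, possibly empty, tuple of self-adjoint polynomials with $Q(x)=0$, and
let $\nu_Q$ be the spectral distribution of $|\partial Q(x)|\in M_d(\cE)$ with respect to
$\Tr$. We say that $Q$ is of {\it determinant class} if
$\int_{(0,1)}\log s\,d\nu_Q(s)>-\infty$. The orbit $x^{[k]}$ satisfies the relations
\begin{equation}\label{F-2.3}
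F_k(X):=\Bigl(\bigl(X_j-P(X_{j-1})\bigr)_{1\le j\le k},\
\bigl(Q(X_j)\bigr)_{0\le j\le k}\Bigr)=0.
\end{equation}
Let $n_k(s)$ be the trace of the spectral projection of $|\partial F_k(x^{[k]})|$ for
$[0,s]$. Since $\ker J_k\subset\ker\partial F_k(x^{[k]})$, we have $n_k(s)\ge D$.

\begin{lemma}\label{L-2.2}
Assume that $Q$ is of determinant class and $\ker\partial Q(x)=Z$. There is an increasing
function $\omega$ with $\omega(0+)=0$ such that
$$
\int_0^\sigma\bigl(n_k(s)-D\bigr)\frac{ds}s\le k\,\omega(\sigma)
$$
for all $k\ge1$ and all small $\sigma>0$.
\end{lemma}

\begin{proof}
Let $0<s<1$. Consider vectors $\xi=\zeta+\eta$, where $\zeta$ lies in the spectral
subspace $\{|J_k|>s\}$ of the domain of $J_k$, and each $\eta_j$ lies in the spectral
subspace $\{|\partial Q(\theta^j(x))|>s\}$. They form a submodule of codimension
$$
D+\Tr1_{[0,s^2]}(G_k)+(k+1)\,\nu_Q((0,s]).
$$
The two groups of relations in \eqref{F-2.3} give
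$$
\|\partial F_k\,\xi\|\ge s\|\zeta\|-(1+\|\partial P(x)\|)\|\eta\|,\qquad
\|\partial F_k\,\xi\|\ge s\|\eta\|.
$$
Hence $\|\partial F_k\,\xi\|\ge2cs^2\|\xi\|$ with $c>0$ independent of $k$ and $s$. So
$n_k(cs^2)$ is at most the above codimension, and
$$
\int_0^\sigma\bigl(n_k(cs^2)-D\bigr)\frac{ds}s
\le\frac12\Tr\log^+(\sigma^2/G_k)+(k+1)\int_{(0,\sigma)}\log(\sigma/s)\,d\nu_Q(s).
$$
Lemma \ref{L-2.1}\,(3), the assumption on $Q$ and a change of variable finish the proof.
\end{proof}

\section{Entropy formula}

This section is devoted to our main theorem.

\begin{thm}\label{T-3.1}
Let $\theta$ be a trace-preserving automorphism of $\cM=W^*(x)$ with
$\theta(\cA)\subset\cA$.
\begin{itemize}
\item[(1)] We always have $\ent(\theta)\le\lambda(\theta)$.
\item[(2)] If $x$ satisfies a finite system $Q$ of relations of determinant class such
that $\delta_0(x)\ge\dim\ker\partial Q(x)$, then
$$
\ent(\theta)=\lambda(\theta)=\log\det\bigl(p-u^*\partial P(x)\,p\bigr).
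$$
\end{itemize}
\end{thm}

For example, (2) applies with empty $Q$ whenever $\chi(x)>-\infty$, since then
$\delta_0(x)=d$. In general $\delta_0(x)\le\dim\ker\partial Q'(x)$ for every finite
system $Q'$ of relations \cite{CSh,J3}. The hypothesis of (2) therefore implies
\begin{equation}\label{F-3.1}
\ker\partial Q(x)=Z,\qquad\delta_0(x)=D.
\end{equation}

Part (1) is a linearization at one scale. For (2) we compare a fixed scale $\eps$ with a
scale $\delta$ that is exponentially small in $k$. At scale $\delta$ the whole orbit
segment can be linearized, and the determinant appears. Lemma \ref{L-2.2} will show that
the passage from $\eps$ to $\delta$ costs little more than $D\log(1/\delta)$.

We fix a finite system $Q$ of relations. Constants $C$ depend only on $d,R,P,Q$, and never
on $k$ or $N$. Jacobians evaluated at matrices act on tuples of matrices by left and right
multiplication. They preserve self-adjoint tuples, and we regard them as operators on
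these real Euclidean spaces. If $W$ is a self-adjoint polynomial expression in Jacobians
and their adjoints, and $g$ is continuous, then
\begin{equation}\label{F-3.2}
N^{-2}\Tr g(W(X))\ \text{ is arbitrarily close to }\ \Tr g(W(x^{[k]}))
\end{equation}
for good microstates $X$. Indeed, for polynomial $g$ both sides are the same sum of
products of two moments.

It is convenient to use the averaged norm
$$
|H|:=\Bigl(\frac1{k+1}\sum_{j=0}^k\|H_j\|_2^2\Bigr)^{1/2}\le\max_j\|H_j\|_2,
$$
with the same factor $(k+1)^{-1}$ on the target space of $F_k$. Define $\bK'_\eps(k)$ like
$\bK_\eps(x,\theta;k)$, but with diameters measured in $|\cdot|$. By a {\it difference}
of a set we mean a difference of two of its points.

\begin{lemma}\label{L-3.2}
Let $k\ge1$ and $0<\rho<1/2$. Let $\Omega$ be a set of good microstates of $x^{[k]}$ of
$|\cdot|$-diameter at most $\rho$, and let $X\in\Omega$. Then $\Omega$ is a union of at
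most $\exp(CkN^2\rho\log(1/\rho))$ pieces whose differences $H$ satisfy
\begin{equation}\label{F-3.3}
|\partial F_k(X)H|\le C\rho^{3/2}.
\end{equation}
In particular, with $B_j(X):=\partial P(X_{j-1})\cdots\partial P(X_0)$,
\begin{equation}\label{F-3.4}
\|H_j-B_j(X)H_0\|_2\le C^k\rho^{3/2},\qquad
\|\partial Q(X_0)H_0\|_2\le C\sqrt k\,\rho^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $|F_k|\le\rho^2$ on $\Omega$. For $X'\in\Omega$ put
$$
E:=\partial F_k(X)(X'-X)-F_k(X')+F_k(X).
$$
Every entry $E_a$ has operator norm at most $C$. Expanding monomials, every term of $E_a$
contains two factors from $X'-X$. Each $X_j$ occurs in boundedly many relations, so
H\"older's inequality gives $\sum_a\|E_a\|_1\le Ck\rho^2$. Split $E=E'+E''$, where $E'_a$
carries the singular values of $E_a$ that are at most $\rho$. Then
$$
|E'|^2\le C\rho^3,\qquad\sum_a\operatorname{rank}E''_a\le Ck\rho N.
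$$
A matrix of rank $r$ and norm at most $C$ is a product of an $N\times r$ and an
$r\times N$ matrix of bounded norm. By comparing volumes, such matrices are covered by
$(C\rho^{-3/2})^{4Nr}$ sets of operator norm diameter $\rho^{3/2}$. The number of possible
lists of ranks is polynomial in $N$. Grouping the points $X'$ according to the sets
containing the $E''_a$ gives \eqref{F-3.3} with the stated number of pieces. Each block of
\eqref{F-3.3} has $\|\cdot\|_2$-norm at most $C\sqrt k\,\rho^{3/2}$, and \eqref{F-3.4}
follows by induction on $j$.
\end{proof}

\begin{lemma}\label{L-3.3}
Let $S>0$ and $S'\ge0$ be operators on an $n$-dimensional Euclidean space. A set whose
differences satisfy $\<SH,H\>\le1$ is a union of at most
$5^n\bigl(\det(S+S')/\det S\bigr)^{1/2}$ sets whose differences satisfy $\<S'H,H\>\le1$.
\end{lemma}

\begin{proof}
Take a maximal $1/2$-separated subset for the norm defined by $S+S'$. The open balls of
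radius $1/4$ around its points are disjoint and lie in an $S$-ball of radius $5/4$.
Compare volumes.
\end{proof}

\medskip\noindent
{\it Proof of Theorem \ref{T-3.1}\,(1).}\enspace
Fix $l\ge1$. As the finite system $Q$ and the number $M>0$ increase, the operator
$W:=(1+M|\partial Q(x)|^2)^{-1/2}$ tends strongly to $p$. Also
$\det(p+8pS_lp)\le9^d\det(pS_lp)$. So we can fix $Q$ and $M$ with
\begin{equation}\label{F-3.5}
\log\det(1+8WS_lW)\le\log\det(pS_lp)+d\log9+1.
\end{equation}

Let $\rho$ be small, and let $\Omega$ be a set of good microstates of $x^{[l]}$ whose
components $X_0$ form a set of diameter at most $\rho$. Then $\Omega$ has diameter at most
$C^l\rho$. By Lemma \ref{L-3.2} it splits into at most $e^{N^2}$ pieces whose differences
satisfy
$$
\|H_j-B_j(X)H_0\|_2\le\rho/2,\qquad M\|\partial Q(X_0)H_0\|_2^2\le\rho^2.
$$
Apply Lemma \ref{L-3.3} to the initial components of each piece, with
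$$
S=\frac{1+M|\partial Q(X_0)|^2}{2\rho^2},\qquad
S'=\frac4{\rho^2}\sum_{j=0}^lB_j(X)^*B_j(X).
$$
The differences of the resulting parts satisfy $\max_j\|H_j\|_2\le\rho$. By \eqref{F-3.2}
and \eqref{F-3.5}, $\Omega$ has been cut into at most $\exp(N^2b_l)$ parts, where
$$
b_l:=\tfrac12\log\det(pS_lp)+d\log15+2.
$$
On each part the components $X_l$ again have diameter at most $\rho$, so we can repeat
the procedure on the next block of length $l$. Thus
$\bK_\rho(x,\theta;ml)\le\bK_\rho(x)+mb_l$ for all $m$ and all small $\rho$. Hence
$\ent(\theta)\le b_l/l$, which tends to $\lambda(\theta)$ by Lemma \ref{L-2.1}\,(2).\qed

\bigskip
In the next two lemmas $Q$ is as in Theorem \ref{T-3.1}\,(2), so that \eqref{F-3.1}
holds.

\begin{lemma}\label{L-3.4}
There is a function $\omega_1$ with $\omega_1(0+)=0$ such that, for all small $\eps$, all
$0<\delta<\eps$ and all $k\ge1$,
$$
\bK'_\delta(k)\le\bK_\eps(x,\theta;k)+D\log\frac1\delta+k\,\omega_1(\eps)
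+C\log\log\frac1\delta.
$$
\end{lemma}

\begin{proof}
Consider a piece given by Lemma \ref{L-3.2}, and let $V$ be the spectral subspace of
$|\partial F_k(X)|$ for $[0,\rho^{1/4}]$. By \eqref{F-3.3}, the component of a difference
orthogonal to $V$ has norm at most $C\rho^{5/4}$. This is at most $\rho^{6/5}/2$ once
$\rho$ is below a constant independent of $k$. The projection of the piece to $V$ has
diameter at most $\rho$, so it splits into $(C\rho^{-1/5})^{\dim V}$ parts of diameter
$\rho^{6/5}/2$. By \eqref{F-3.2}, $N^{-2}\dim V$ exceeds $n_k(\rho^{1/4})$ by as little as
we wish. Therefore
\begin{equation}\label{F-3.6}
\bK'_{\rho^{6/5}}(k)\le\bK'_\rho(k)+Ck\rho\log\frac1\rho
+n_k(\rho^{1/4})\log(C\rho^{-1/5}).
\end{equation}

Choose $\rho_0\in[\eps,\eps^{5/6})$ and $n\le C\log\log(1/\delta)$ so that the sequence
$\rho_{i+1}=\rho_i^{6/5}$ has $\rho_n=\delta$. Note that
$\bK'_{\rho_0}(k)\le\bK_\eps(x,\theta;k)$. Sum \eqref{F-3.6} over
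$\rho=\rho_0,\dots,\rho_{n-1}$. The middle terms add up to at most $Ck\eps^{1/2}$. In the
last terms write $n_k=D+(n_k-D)$. The contribution of $D$ is at most
$D\log(1/\delta)+Cn$. For the rest, note that the intervals
$[\rho_i^{1/4},\rho_i^{5/24}]$ lie in $(0,\eps^{1/6}]$, have disjoint interiors, and have
length $\frac1{24}\log(1/\rho_i)$ for the measure $ds/s$. Since $n_k$ is increasing, Lemma
\ref{L-2.2} gives
$$
\sum_i\bigl(n_k(\rho_i^{1/4})-D\bigr)\log(C\rho_i^{-1/5})
\le C\int_0^{\eps^{1/6}}\bigl(n_k(s)-D\bigr)\frac{ds}s\le Ck\,\omega(\eps^{1/6}).
$$
We may thus take $\omega_1(\eps)=C\eps^{1/2}+C\omega(\eps^{1/6})$.
\end{proof}

\begin{lemma}\label{L-3.5}
There is a $c>0$ such that, as $\delta\searrow0$ with $k=\lfloor c\log(1/\delta)\rfloor$,
$$
\bK_{\delta^{5/4}}(x)\le\bK'_\delta(k)+\frac D4\log\frac1\delta-k\lambda(\theta)+o(k).
$$
\end{lemma}

\begin{proof}
Choose $c$ so small that $\|S_k\|\le\delta^{-1/2}$ and that the factor $C^k$ in
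\eqref{F-3.4} is at most $\delta^{-1/2}$. Every good microstate of $x$ is the initial
component of a microstate of $x^{[k]}$. So it suffices to cover the initial components of
a set $\Omega$ of $|\cdot|$-diameter at most $\delta$.

Cut $\Omega$ by Lemma \ref{L-3.2}, which takes at most $e^{N^2}$ pieces for small
$\delta$. Put $S:=S_k+\delta^{-1}|\partial Q(x)|^2$, and let $S(X)$ be the same expression
evaluated at $X$. By \eqref{F-3.4}, the differences of a piece satisfy
$\<S(X)H_0,H_0\>\le Ck\delta^2$. By Lemma \ref{L-3.3} and \eqref{F-3.2},
\begin{equation}\label{F-3.7}
\bK_{\delta^{5/4}}(x)\le\bK'_\delta(k)+C
+\frac12\log\det\bigl(1+Ck\delta^{-1/2}S^{-1}\bigr).
\end{equation}

Let $q\ge p$ be the spectral projection of $|\partial Q(x)|$ for $[0,\delta^{1/8}]$. The
inequality $\|a+b\|^2\ge\frac12\|a\|^2-\|b\|^2$ gives
$S_k\ge\frac12qS_kq-\|S_k\|(1-q)$. Since
$\delta^{-1}|\partial Q(x)|^2\ge\delta^{-3/4}(1-q)$, we get, for small $\delta$,
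$$
S\ge\tfrac12qS_kq+\delta^{-1/2}(1-q).
$$
Using $qS_kq\le\delta^{-1/2}q$, we conclude that the last term in \eqref{F-3.7} is at most
$$
\frac{\Tr q}4\log\frac1\delta-\frac12\log\det(qS_kq)+d\log(Ck).
$$
Here $\Tr q\to D$ by \eqref{F-3.1}, and $\frac12\log\det(qS_kq)\ge k\lambda(\theta)$ by
Lemma \ref{L-2.1}.
\end{proof}

\medskip\noindent
{\it Proof of Theorem \ref{T-3.1}\,(2).}\enspace
Fix a small $\eps$, and let $k=\lfloor c\log(1/\delta)\rfloor$. Lemmas \ref{L-3.4} and
\ref{L-3.5} together give
$$
\bK_{\delta^{5/4}}(x)\le\bK_\eps(x,\theta;k)+D\log\frac1{\delta^{5/4}}
-k\lambda(\theta)+k\,\omega_1(\eps)+o(k).
$$
By \eqref{F-1.2} and \eqref{F-3.1}, there is a sequence $\delta\searrow0$ along which the
left-hand side equals $D\log(1/\delta^{5/4})+o(k)$. Dividing by $k$, we obtain
$\lambda(\theta)\le\ent(\theta)+\omega_1(\eps)$. Let $\eps\searrow0$ and use (1).\qed

\section{Case of free groups and surface groups}

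Let $H$ be a finitely presented non-amenable sofic group, and let
$\ffi\in\mathrm{Aut}(H)$. Write $\theta_\ffi$ for the induced automorphism of $L(H)$, and
put $\Gamma:=H\rtimes_\ffi\<t\>$, so that $tgt^{-1}=\ffi(g)$. We take for $x$ the real and
imaginary parts of generators $s_1,\dots,s_r$ of $H$. Then $\cA=\bC H$, and
$\delta_0(H):=\delta_0(x)$ does not depend on the generators \cite{V4}.

Since $H$ is non-amenable, the coboundaries form a closed subspace of
$Z^1(H;\ell^2\Gamma)$. So $H^1(H;\ell^2\Gamma)$ is a finitely generated Hilbert module for
the right action of $L(\Gamma)$. The operator
$$
(Tc)(g):=t^{-1}c(\ffi(g))
$$
acts on cocycles and on cohomology, and commutes with that action.

\begin{prop}\label{P-4.1}
We have
\begin{equation}\label{F-4.1}
\lambda(\theta_\ffi)=\log\det\bigl(1-T\,|\,Z^1(H;\ell^2\Gamma)\bigr)
=\log\det\bigl(1-T\,|\,H^1(H;\ell^2\Gamma)\bigr).
\end{equation}
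If $\delta_0(H)=1+\beta_1^{(2)}(H)$, then this number equals $\ent(\theta_\ffi)$.
\end{prop}

\begin{proof}
The map $\kappa(g):=g\otimes(g^{-1})^\op$, $\kappa(t):=u$, extends to a trace-preserving
embedding $L(\Gamma)\to\cE\rtimes_\alpha\bZ$. A derivation $\xi$ of $\bC H$ corresponds to
the $\kappa$-cocycle $c(g)=\xi(g)g^{-1}$. Recording $c$ by its values on the generators,
we get a matrix $V$ over $\cE$ that maps $Z$ bijectively onto the range of $\kappa(p_0)$.
Here $p_0\in M_r(L(H))$ is the kernel projection of the Fox matrix of the relators. In
particular $D=\Tr p_0=1+\beta^{(2)}_1(H)$.

Let $J=(\partial\ffi(s_i)/\partial s_j)$ be the Fox matrix of $\ffi$. Evaluating $c$ on
the elements $\ffi(s_i)$ gives $\alpha(V)A=\kappa(J)Vp$, that is,
$Vu^*A=\kappa(t^{-1}J)Vp$. Hence $\lambda(\theta_\ffi)=\log\det(p_0-t^{-1}Jp_0)$, which is
the first equality. The coboundary map identifies the restriction of $T$ to coboundaries
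with $t^{-1}$ on $\ell^2\Gamma$. Since $\det(1-t^{-1})=1$, the second equality follows.

For the last assertion, let $Q$ consist of the relations $s_i^*s_i-1$, $s_is_i^*-1$, and
$w+w^*-2$, $i(w-w^*)$ for the relators $w$. They present $\bC H$, so
$\ker\partial Q(x)=Z$. The entries of $\partial Q(x)$ lie in the group ring of the sofic
group $H\times H^\op$ over the Gaussian integers. Separating real and imaginary parts gives
an integral matrix with the same singular values, counted twice. By the theorem of Elek
and Szab\'o \cite{ES}, the integral of $\log$ over its non-zero singular values is
non-negative. So $Q$ is of determinant class, and Theorem \ref{T-3.1}\,(2) applies.
\end{proof}

We write $\rho^{(2)}(\Gam\end{document}
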